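\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eqd}{\stackrel{d}{=}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{{\sc Exact persistence asymptotics for the stationary KPZ equation and the KPZ fixed point}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the probability that the centered height of a stationary Kardar--Parisi--Zhang (KPZ) interface at a fixed site stays below, or above, a given level until time $T$. In 1999, Kallabis and Krug predicted that it decays with exponent $2/3$, in line with the formula $1-H$ for fractional Brownian motion.\\
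We prove this prediction for the KPZ equation and for the KPZ fixed point, with no logarithmic correction: the probability is asymptotic to a constant times $T^{-2/3}$. For high levels, the constant is the same in both models. We also obtain exact asymptotics for the last zero and construct the height process conditioned to persist forever. Finally, an example shows that self-similarity and stationarity of increments alone do not imply the exponent $1-H$.
\end{abstract}

\section{Introduction}
The persistence probability of a real-valued process $(X_t)_{t\ge0}$ is
\[
p(T):=\pr{X_t\le 1,\ 0\le t\le T},\qquad T>0 .
\]
If $p(T)=T^{-\theta+o(1)}$, then $\theta$ is called the persistence exponent; see the surveys \cite{AS,BMS}. For a process that is self-similar of index $H$ and has stationary increments (SSSI), scaling arguments suggest that $\theta=1-H$.

For fractional Brownian motion (FBM), this is a theorem of Molchan \cite{Mol}. Aurzada \cite{Aur} reduced the error to powers of $\log T$, and Aurzada and Baumgarten \cite{AB} obtained the same precision for logarithmic moving boundaries and for the last zero. The latter article records the removal of the logarithms as an open problem and suggests turning to other SSSI processes. Processes in random scenery are treated in \cite{CGPS}, and sharper and more general bounds for processes with stationary increments are given in \cite{AGP}. Recently, M\"onch \cite{Mon} proved that $p(T)\sim CT^{-(1-H)}$ for FBM with $H<1/2$. Here $\sim$ means that the ratio of the two sides tends to one.

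A main physical source of the problem is the study of fluctuating interfaces. For a \emph{linear} interface equation in its steady state, the height at a fixed site is a FBM, and the relation $\theta=1-H$ appears in this setting in \cite{Krug}. The generic growing interface, however, is described by the \emph{nonlinear} equation of Kardar, Parisi and Zhang \cite{KPZ},
\begin{equation}\label{eq:KPZ}
\partial_t\cH=\tfrac12\partial_y^2\cH+\tfrac12(\partial_y\cH)^2+\xi,\qquad t>0,\ y\in\R,
\end{equation}
where $\xi$ is space-time white noise. Its fluctuations are non-Gaussian and grow like $t^{1/3}$. On the basis of simulations, Kallabis and Krug \cite{KK} predicted that the steady-state persistence exponent is $1-1/3=2/3$ for fluctuations of either sign. It has since been measured in slow-combustion fronts \cite{Mer}. To our knowledge, no proof has been given, even at the level of the exponent.

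We consider two processes $X$.
\begin{enumerate}
\item[(E)] \emph{The stationary KPZ equation.} Here $X_t:=\cH(2t,0)+t/12$, where $\cH$ is the Cole--Hopf solution of \eqref{eq:KPZ} started from an independent standard two-sided Brownian motion.
\item[(F)] \emph{The stationary KPZ fixed point} (\cite{MQR,NQR}). Here $X_t:=\sup_x\{B(x)+\cL(x,0;0,t)\}$ and $X_0:=0$, where $\cL$ is the directed landscape (\cite{DOV}) and $B$ is an independent two-sided Brownian motion with $\E{B(x)^2}=2|x|$.
\end{enumerate}
Both are continuous and centered, and have stationary increments. The process (F) is the scaling limit of (E), and it is SSSI with $H=1/3$. Our results are as follows.

\begin{itemize}
\item The prediction of Kallabis and Krug holds, with exact asymptotics.
\begin{thm}\label{thm:main}
Let $\sigma\in\{+1,-1\}$.
\begin{enumerate}
\item In case {\rm(F)}, there is $C_\sigma\in(0,\infty)$ such that, for every $x>0$,
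\[
\pr{\sigma X_t\le x,\ 0\le t\le T}\sim C_\sigma\, x^2\,T^{-2/3},\qquad T\to\infty .
\]
\item In case {\rm(E)}, for every $x>0$ there is $V_\sigma(x)\in(0,\infty)$ such that
\[
\pr{\sigma X_t\le x,\ 0\le t\le T}\sim V_\sigma(x)\,T^{-2/3},\qquad T\to\infty .
\]
\item In case {\rm(E)}, the relation in part 1 holds with the same constant $C_\sigma$ whenever $x\to\infty$ and $T/x^3\to\infty$. In particular, $V_\sigma(x)\sim C_\sigma x^2$ as $x\to\infty$.
\end{enumerate}
\end{thm}

\item The method also applies to the probability that the height does not return to its initial value, which is the quantity measured in the physics literature, and to the conditioned process.
\begin{prop}\label{prop:related}
Let $\sigma\in\{+1,-1\}$, and let $X$ be as in {\rm(E)} or {\rm(F)}.
\begin{enumerate}
\item There is $D_\sigma\in(0,\infty)$, depending on the model, such that
\[
\pr{\sigma X_t<0,\ 1\le t\le T}\sim D_\sigma T^{-2/3},\qquad T\to\infty.
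\]
In case {\rm(F)}, the last zero $\zeta$ of $X$ in $[0,1]$ satisfies $\pr{\zeta<\epsilon}\sim(D_{+1}+D_{-1})\,\epsilon^{2/3}$ as $\epsilon\downarrow0$.
\item For every $x>0$, the law of $X$ given $\{\sigma X_t\le x,\ 0\le t\le T\}$ converges weakly in $C[0,\infty)$ as $T\to\infty$.
\end{enumerate}
\end{prop}

\item The scaling heuristic behind the prediction is false in general, even under the strongest moment and regularity assumptions. A proof therefore has to use the dynamics of the interface.
\begin{prop}\label{prop:counter}
There are a symmetric SSSI process $Y$ with $H=1/3$ and constants $c,C>0$ such that, almost surely, $\sup_{t\le1}|Y_t|\ge c$ and $|Y_t-Y_u|\le C|t-u|^{1/3}$ for all $t,u$, whereas
\[
\pr{Y_t\le1,\ 0\le t\le T}\ge c\,T^{-1/4},\qquad T\ge1 .
\]
\end{prop}
\end{itemize}

Let us describe the proof of Theorem~\ref{thm:main}. Time reversal turns persistence into the event that a process is close to its running maximum, and we compare the time spent there with the growth of the maximum. Such comparisons go back to \cite{Mol,AGP}. The difficulty is that the interface might have an atypical shape at these rare times. We deal with it by looking at the level at which the desired upper bound is worst. At that level a doubling inequality holds automatically, and it controls the shape. No correlation inequality is needed. This yields an infinite invariant measure for the process reflected at its maximum. We show that it is unique by combining Hopf's ratio ergodic theorem with a coupling of two interfaces. The ratio ergodic theorem is used for a similar purpose in \cite{BBE}, in the context of critical random recursions.

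Section~\ref{sec:flow} collects what we need about the KPZ dynamics, and Section~\ref{sec:upper} contains the sharp upper bound. The three results are proved in Sections~\ref{sec:proof}, \ref{sec:related} and \ref{sec:counter}.

\section{The KPZ flow}\label{sec:flow}
We treat both processes at once, using a family of models indexed by $\beta\in[1,\infty]$. For $\beta<\infty$, \emph{model $\beta$} started from $f$ is
\[
h^f_t(y):=\beta^{-1}\bigl(\cH(2\beta^3t,2\beta^2y)+\beta^3t/12\bigr),
\]
where $\cH(0,\cdot)$ is chosen so that $h^f_0=f$. Model $\infty$ is the KPZ fixed point. For $t>0$ we have, respectively,
\begin{equation}\label{eq:var}
h^f_t(y)=\frac1\beta\log\int_\R e^{\beta(f(x)+\cL_\beta(x,0;y,t))}\dd x,\qquad
h^f_t(y)=\sup_{x\in\R}\{f(x)+\cL_\infty(x,0;y,t)\},
\end{equation}
where $e^{\beta\cL_\beta}$ is the rescaled Green's function of the stochastic heat equation and $\cL_\infty=\cL$. The \emph{noise} in a time interval is the collection of the kernels $\cL_\beta(\cdot,u;\cdot,t)$ with $u<t$ in that interval.

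Let $B$ be as in (F), independent of the noise, and put $B_m(x):=B(x)+mx$. We fix the sign $\sigma$ and write
\[
X_t:=h^B_t(0),\qquad Z^f_t:=-\sigma h^f_t(0),\qquad Z:=Z^B=-\sigma X .
\]
Thus (E) and (F) correspond to $\beta=1$ and $\beta=\infty$. If $h^f$ follows model $\beta$ and $a\beta\ge1$, then
\begin{equation}\label{eq:scaling}
a^{-1}h^f_{a^3t}(a^2y)\ \text{ follows model $a\beta$, started from }\ f^{(a)}(x):=a^{-1}f(a^2x).
\end{equation}
Set $w(x):=1+|x|$, $\|f\|:=\sup|f|/w$ and $\|f\|_*:=\sup|f|/w^{3/4}\ge\|f\|$. Let $\cC$ be the space of continuous $f$ with $\|f\|<\infty$. The oscillation of a function on $I$ is denoted by $\osc_I$. Constants $c,C$ may change from line to line and never depend on $\beta$.

By \eqref{eq:var}, the map $f\mapsto h^f_t(y)$ is monotone and convex, commutes with adding constants, and satisfies $h^{f\vee g}\le (h^f\vee h^g)+1$. Let $f_I$ equal $f$ on $I$ and $-\infty$ elsewhere. With $\kappa_\beta:=2e^{-\beta}/\beta\le 1$ and $\kappa_\infty:=0$, formula \eqref{eq:var} also gives, at each point $(t,y)$,
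\begin{equation}\label{eq:trunc}
h^{f_{I^c}}\le h^f-1\quad\Longrightarrow\quad h^f-\kappa_\beta\le h^{f_I}\le h^f .
\end{equation}
We use the following known facts.

\begin{enumerate}
\item[(K1)] \emph{Flow} (\cite[Section~2]{AJRS}, \cite[Sections~9 and 10]{DOV}). The noise is stationary in time and independent over non-overlapping time intervals. Almost surely, for all $f\in\cC$, the function $h^f$ is continuous on $[0,\infty)\times\R$, and $h^f_{u+\cdot}$ is the solution started from $h^f_u$ and driven by the noise after time $u$. Shear invariance holds: as processes,
\begin{equation}\label{eq:shear}
h^{B_m}_t(y)\eqd h^B_t(y+mt/2)+my+m^2t/4 .
\end{equation}
For $x<x'$, the function $y\mapsto\cL_\beta(x',0;y,1)-\cL_\beta(x,0;y,1)$ is nondecreasing. By \eqref{eq:var}, for $f,g\in\cC$ and $D\in\R$,
\begin{equation}\label{eq:quad}
y\mapsto h_1^{g_{[D,\infty)}}(y)-h_1^{f_{(-\infty,D]}}(y)\quad\text{is nondecreasing.}
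\end{equation}

\item[(K2)] \emph{Invariant measures} (\cite[Theorems~1.1 and 1.2]{GRSS}, \cite[Theorem~2.1]{BSS}). We have $h^{B_m}_t-h^{B_m}_t(0)\eqd B_m$ for all $t,m$. For $m>0$ there is a pair $(B^-,B^+)$, independent of the noise, such that $B^\pm\eqd B_{\pm m}$ and the increments of $h^{B^+}_1-h^{B^-}_1$ have the same law as those of
\[
\Gamma_\beta(y):=\frac1\beta\log\int_{-\infty}^ye^{\beta W(x)}\dd x\quad(\beta<\infty),\qquad \Gamma_\infty(y):=\sup_{x\le y}W(x).
\]
Here $W$ is a two-sided Brownian motion with variance parameter $4$ and drift $2m$.

\item[(K3)] \emph{Convergence} (\cite[Corollary~1.9]{Wu}). For $f^1,\dots,f^d\in\cC$, the functions $h^{f^1},\dots,h^{f^d}$ of model $\beta$ converge jointly in law to those of model $\infty$ as $\beta\to\infty$, locally uniformly on $(0,\infty)\times\R$.

\item[(K4)] \emph{Time reversal.} For $T>0$,
\[
\bigl(h^B_T(0)-h^B_{T-t}(y)\bigr)_{t\le T,\,y\in\R}\eqd\bigl(h^B_t(y)\bigr)_{t\le T,\,y\in\R}.
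\]
Indeed, this identity holds for the height function of the stationary asymmetric simple exclusion process at density $1/2$: reversing time exchanges the rates of upward and downward corner flips, and so does changing the sign. The identity is unaffected by rescaling and by subtracting a multiple of $t$. It passes to $\beta<\infty$ by the weakly asymmetric limit of \cite{BG}, and to $\beta=\infty$ by (K3).

\item[(K5)] \emph{Moments.} For $p\ge1$, we have $\E{|X_t|^p}^{1/p}\le C_p(t^{1/4}+t^{1/3})$ for all $t$ and $\beta$. By \eqref{eq:scaling}, (K3) and Fatou's lemma, it suffices to consider $\beta=1$. There, \cite[Theorems~1.13 and 1.14]{CG} give $\pr{|X_t|>vt^{1/3}}\le Ce^{-cv^{3/2}}$ for $t\ge t_0$. For $t\le t_0$, the variable $X_t\eqd X_{t_0+t}-X_{t_0}$ thus has bounded exponential moments. Now use $|X_t|\le|e^{X_t}-1|e^{|X_t|}$ and the standard bound $\E{|e^{X_t}-1|^p}^{1/p}\le C_pt^{1/4}$, which follows from the mild form of the stochastic heat equation and Burkholder's inequality.

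\item[(K6)] \emph{No atoms.} For $f\in\cC$ and $t>0$, the law of $h^f_t(0)$ has no atoms. For $\beta<\infty$ it has a density (\cite{CHN}). For $\beta=\infty$, the supremum in \eqref{eq:var} is attained in some $[-n,n]$. Given its values at $\pm(n+1)$, the law of $\cL(\cdot,0;0,t)$ on $[-n-1,n+1]$ is absolutely continuous with respect to that of a Brownian bridge (\cite{CH}). On $[-n,n]$, this bridge is the sum of a nondegenerate Gaussian constant and an independent process, which gives the claim.

\item[(K7)] \emph{Tails of the landscape.} By \cite[Corollary~10.7]{DOV} and scaling, for each $\delta>0$ there is a random variable $Q$ with $\pr{Q>v}\le Ce^{-cv^{3/2}}$, where $c,C$ are absolute, such that
\[
|\cL(x,0;0,t)+x^2/t|\le Q\,\delta^{1/3}\log^2(3+|x|\delta^{-2/3}),\qquad x\in\R,\ 0<t\le\delta .
\]
The variables $\cL(0,0;0,1)$ and $2^{2/3}\sup_x\cL(x,0;0,1)$ have the GUE and GOE Tracy--Widom laws (\cite{DOV,Joh}). Hence, by \cite{RRV}, for $v\ge1$,
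\[
\pr{\cL(0,0;0,1)>v}\ge e^{-Cv^{3/2}},\qquad \mathbb P\bigl[\sup\nolimits_x\cL(x,0;0,1)<-v\bigr]\ge e^{-Cv^3}.
\]
\end{enumerate}

We first extend (K5) and (K3) to the form in which we need them.

\begin{lem}\label{lem:moments}
Let $K,n,p\ge1$. The random variables
\[
\sup_{\|f\|\le K}\,\sup_{t\le n}|h^f_t(0)|\qquad\text{and}\qquad\sup_{\|f\|\le K}\|h^f_u\|
\]
have $p$-th moments that are bounded uniformly in $\beta$ and $u\le n$.
\end{lem}

\begin{proof}
Put $m:=K+1$ and $N:=\sup_x(|B(x)|-|x|)$, which has all moments. Fix $(t,y)$ and let $G=G(t,y):=\max_{\mu\in\{0,\pm m\}}|h^{B_\mu}_t(y)|$. Let $\|f\|\le K$. Since $f\le K+N+(B_m\vee B_{-m})$, we have $h^f\le K+N+G+1$ at $(t,y)$.

Next, let $D:=G+1$ and $I:=[-D,D]$. Then $B_{I^c}\le (B_m\vee B_{-m})-2D$, so $h^{B_{I^c}}\le-G-1\le h^B-1$. By \eqref{eq:trunc}, $h^{B_I}\ge-G-1$. As $f\ge B_I-K-N-mD$, we conclude that
\[
|h^f_t(y)|\le K+N+(K+2)(G(t,y)+1).
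\]
It remains to prove the two bounds with $B_\mu$ in place of $f$. By (K1) and (K2), the process $h^{B_\mu}_\cdot(0)$ has stationary increments. By \eqref{eq:shear}, (K2) and (K5), every $L^p$ norm of $h_t^{B_\mu}(0)$ is $O(t^{1/4})$ for $t\le n$, uniformly in $\beta$. Kolmogorov's criterion gives the first bound. The second then follows from (K2).
\end{proof}

From now on, the notation $\beta_k\to\beta$ is used only when $\beta=\infty$ or $\beta_k=\beta$ for all $k$.

\begin{lem}\label{lem:cont}
Let $\beta_k\to\beta$, and let $f^i_k,f^i\in\cC$ satisfy $\|f^i_k-f^i\|\to0$ for $i\le d$. Then $(Z^{f^i_k})_{i\le d}$ in model $\beta_k$ converges in law in $C[0,\infty)^d$ to $(Z^{f^i})_{i\le d}$ in model $\beta$.
\end{lem}

\begin{proof}
If $\|g-f\|\le1$, monotonicity and convexity give $|h^g-h^f|\le\|g-f\|\,(h^{f+w}-h^f)$. By Lemma~\ref{lem:moments}, we may therefore assume that $f^i_k=f^i$ and $\beta=\infty$. In view of (K3), only small times need attention. Given $f\in\cC$ and $\epsilon>0$, choose $b$ with $|f(x)-f(0)|\le\epsilon+b|x|$. Let $\delta\le1/b$, and apply \eqref{eq:scaling} with $a=\delta$ to the initial conditions $\pm b|x|$. Once $\delta\beta_k\ge1$, Lemma~\ref{lem:moments} yields $\mathbb E[\sup_{t\le\delta^3}|h^f_t(0)-f(0)|]\le\epsilon+C\delta$, as required.
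\end{proof}

The next lemma says that, with positive probability, $Z^g$ rises quickly while depending only on the values of $g$ near the origin.

\begin{lem}\label{lem:push}
Let $K\ge1$ and $A\in(0,1]$. There are $\delta\in(0,1]$, $c_0>0$ and $\beta_0\in[1,\infty)$ with the following property. For $\beta\in[\beta_0,\infty]$, there is an event of probability at least $c_0$, determined by the noise in $[0,1]$, on which all $g\in\cC$ with $\|g\|\le K$ satisfy
\[
Z^g_\delta\ge3K+2\qquad\text{and}\qquad 0\le h^g_t(0)-h^{g_{[-A,A]}}_t(0)\le\kappa_\beta,\quad 0\le t\le\delta .
\]
\end{lem}

\begin{proof}
Let $\delta$ be small. Choose $\psi\in\cC$ with $\psi\le Kw$, $\psi=Kw$ outside $[-A,A]$, and $\psi=-2/\delta$ on $[-A/2,A/2]$. By monotonicity and \eqref{eq:trunc}, both assertions hold on the event
\begin{equation}\label{eq:open}
\Bigl\{\max_{t\le\delta}h^\psi_t(0)<\min_{t\le\delta}h^{-Kw}_t(0)-1\Bigr\}\cap\bigl\{Z^{\sigma Kw}_\delta>3K+2\bigr\}.
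\end{equation}
These conditions are open. By Lemma~\ref{lem:cont}, it is enough to show that \eqref{eq:open} has positive probability for $\beta=\infty$.

Suppose that $Q\le1/\delta$ in (K7), and let $0<t\le\delta$. For small $\delta$, we then have $Kw(x)+\cL(x,0;0,t)\le-x^2/(2\delta)$ for $|x|\ge A/2$, and $\cL(x,0;0,t)\le1/\delta$ for $|x|\le A/2$. Consequently,
\[
h^\psi_t(0)\le-A^2/(8\delta),\qquad\text{whereas}\qquad h^{-Kw}_t(0)\ge-K+\cL(0,0;0,t)\ge-K-2\delta^{-2/3}.
\]
So the first event in \eqref{eq:open} occurs. On it, \eqref{eq:trunc} gives $h^{Kw}_\delta(0)\le2K+\sup_x\cL(x,0;0,\delta)$. Hence the second event occurs as well, provided that
\[
\sup_x\cL(x,0;0,\delta)<-5K-2\quad(\text{if }\sigma=+1),\qquad \cL(0,0;0,\delta)>4K+2\quad(\text{if }\sigma=-1).
\]
By (K7) and scaling, each of these has probability at least $e^{-C/\delta}$, with $C=C(K)$. For small $\delta$, this exceeds the bound $Ce^{-c\delta^{-3/2}}$ on $\pr{Q>1/\delta}$.
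\end{proof}

Finally, solutions driven by the same noise nearly agree around the origin, up to an additive constant. It is essential that the error is small compared with $1/\beta$, which is one unit of height in \eqref{eq:KPZ}. The proof uses the familiar device of squeezing increments between two stationary solutions; see \cite{CP,BBS}.

\begin{lem}\label{lem:coal}
Let $K\ge1$ and $\epsilon>0$. There are $A\in(0,1]$ and $\beta_0<\infty$ with the following property. For $\beta\in[\beta_0,\infty]$, there is an event of probability at least $3/4$, determined by the noise in $[0,1]$, on which
\[
\osc_{[-A,A]}\bigl(h^f_1-h^{f'}_1\bigr)\le\epsilon/\beta\qquad\text{for all $f,f'\in\cC$ with }\|f\|,\|f'\|\le K .
\]
\end{lem}

\begin{proof}
All solutions are evaluated at time $1$ and on $[-1,1]$. Call an event \emph{likely} if it has probability at least $0.95$ for all large $\beta\le\infty$.

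By Lemma~\ref{lem:moments}, we can fix $D>0$ such that $h^{(K+1)w}-D\le h^{-Kw}-1$ is likely. If $\|f\|\le K$, then $f\le(K+1)w-D$ outside $[-D,D]$. So on this event, \eqref{eq:trunc} applies to all such $f$, both with $I=(-\infty,D]$ and with $I=[-D,\infty)$.

Take $B^\pm$ from (K2) with $m\ge 1$. On $(-\infty,D)$ we have $B^+\le\tilde B+mD$, where $\tilde B(x):=B^+(x)-mx$ has the law of $B$. Hence $h^{B^+_{(-\infty,D)}}\le h^{\tilde B}+mD$, and $\max_{[-1,1]}h^{\tilde B}$ is tight, uniformly in $m$ and $\beta$. On the other hand, \eqref{eq:shear}, (K2) and (K5) give $\mathbb E[\max_{[-1,1]}|h^{B^+}-m^2/4|]\le Cm$. We can thus fix $m$ so large that it is likely that \eqref{eq:trunc} applies to $B^+$ with $I=[D,\infty)$. The same holds for $B^-$ with $I=(-\infty,-D]$.

Suppose that these three events occur. For $-1\le y_1<y_2\le1$, write $\Delta g:=g(y_2)-g(y_1)$. By \eqref{eq:trunc} and \eqref{eq:quad},
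\[
\Delta h^f\le\Delta h^{f_{(-\infty,D]}}+\kappa_\beta\le\Delta h^{B^+_{[D,\infty)}}+\kappa_\beta\le\Delta h^{B^+}+2\kappa_\beta .
\]
Similarly, $\Delta h^f\ge\Delta h^{B^-}-2\kappa_\beta$. Therefore
\[
\osc_{[-A,A]}(h^f-h^{f'})\le\osc_{[-A,A]}(h^{B^+}-h^{B^-})+4\kappa_\beta ,
\]
and the oscillation on the right has the law of $\Gamma_\beta(A)-\Gamma_\beta(-A)$.

The event $\{\sup_{[-A,A]}W<\sup_{(-\infty,-A]}W\}$ has probability at least $0.99$ if $A$ is small. On it, $\Gamma_\infty(A)=\Gamma_\infty(-A)$, and
\[
\beta\bigl(\Gamma_\beta(A)-\Gamma_\beta(-A)\bigr)=\log\Bigl(1+\int_{-A}^Ae^{\beta W}\Big/\int_{-\infty}^{-A}e^{\beta W}\Bigr)\longrightarrow0,\qquad\beta\to\infty .
\]
Since also $\beta\kappa_\beta\to0$, the assertion holds on the intersection of four likely events. By Fubini's theorem, we may fix a value of $(B^-,B^+)$ so as to obtain an event that depends on the noise only.
\end{proof}

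\section{A sharp upper bound on the survival probability}\label{sec:upper}
In model $\beta$, set
\[
p_\beta(T,a):=\pr{\sigma X_t\le a,\ 0\le t\le T},\qquad U_\beta(T,a):=\int_0^Tp_\beta(t,a)\dd t .
\]
By \eqref{eq:scaling}, for $a\ge1$ and $b>0$,
\begin{equation}\label{eq:Uscale}
p_\beta(T,ab)=p_{a\beta}(T/a^3,b),\qquad U_\beta(T,ab)=a^3U_{a\beta}(T/a^3,b).
\end{equation}
We introduce the running maximum, the reflected process and the shape of the interface:
\[
M_t:=\max_{u\le t}Z_u,\qquad R_t:=M_t-Z_t,\qquad \eta_t:=h^B_t-X_t .
\]
Since $R_t=\max_{u\le t}\sigma(X_t-X_{t-u})$, property (K4) gives
\begin{equation}\label{eq:reversal}
(\eta_t,R_t)\eqd\Bigl(-B,\ \max_{u\le t}\sigma X_u\Bigr),\qquad\text{and so}\qquad p_\beta(t,a)=\pr{R_t\le a}.
\end{equation}

Let $\fm$ denote $\E{M_1}$ in model $\infty$; it is positive by Lemma~\ref{lem:push}. For $T\ge1$, the variable $T^{-1/3}M_T$ in model $\beta$ has the law of $M_1$ in model $\beta T^{1/3}$. The latter is bounded in $L^2$ by (K5) and Kolmogorov's criterion, and it converges in law as $T\to\infty$ by Lemma~\ref{lem:cont}, applied conditionally on $B$. Hence, uniformly in $\beta$,
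\begin{equation}\label{eq:EM}
\E{M_T}\le CT^{1/3}\quad(T\ge1),\qquad \E{M_T}\sim\fm\,T^{1/3}\quad(T\to\infty).
\end{equation}

We begin by showing that a polynomial bound in the level controls the shape of the interface at the times when $R_t$ is small. A set of functions is called \emph{$\ell$-local} if it is the preimage of a Borel subset of $C[-\ell,\ell]$ under restriction.

\begin{lem}\label{lem:shape}
Suppose that $U_\beta(T,b)\le\rho\,b^2$ for all $b\ge1$. Then, for all $a,\ell,K\ge1$ and every $\ell$-local set $E$,
\begin{align}
\int_0^T\pr{R_t\le a,\ \eta_t\in E}\dd t&\le C\rho\,a^2\,\ell\;\pr{B\in E}^{1/2},\label{eq:shape1}\\
\int_0^T\pr{R_t\le a,\ \|\eta_t\|_*>K}\dd t&\le C\rho\,a^2e^{-cK^2},\label{eq:shape2}
\end{align}
where $c$ and $C$ are absolute constants.
\end{lem}

\begin{proof}
Write $B=B'+B''$, where $B'$ agrees with $B$ on $[-\ell,\ell]$ and is constant on $(-\infty,-\ell]$ and on $[\ell,\infty)$. The two parts are independent. With $S:=\max|B'|$, we have $|h^B-h^{B''}|\le S$. Let $q(t,b):=\mathbb P[\max_{u\le t}\sigma h^{B''}_u(0)\le b]$. Then
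\[
\mathbb P\Bigl[\max_{u\le t}\sigma X_u\le a\Bigm|B'\Bigr]\le q(t,a+S),\qquad q(t,b)\,\mathbb P\bigl[S\le\sqrt\ell\,\bigr]\le p_\beta(t,b+\sqrt\ell).
\]
The law of $S/\sqrt\ell$ does not depend on $\ell$. By \eqref{eq:reversal}, the left-hand side of \eqref{eq:shape1} is therefore at most
\[
C\,\E{\ind_{\{-B\in E\}}U_\beta(T,a+S+\sqrt\ell)}\le C\rho\,\E{\ind_{\{-B\in E\}}(a+S+\sqrt\ell)^2},
\]
and the Cauchy--Schwarz inequality gives \eqref{eq:shape1}.

If $\|\eta\|_*>K$, then $\max_{[-\ell,\ell]}|\eta|>K(\ell/2)^{3/4}$ for some $\ell\in\{1,2,4,\dots\}$. For $B$, this event has probability at most $Ce^{-cK^2\sqrt\ell}$. Summing \eqref{eq:shape1} over these $\ell$ gives \eqref{eq:shape2}.
\end{proof}

The hypothesis of Lemma~\ref{lem:shape} is of the same kind as the bound that we want to prove. We avoid the circularity by applying the lemma at the worst level.

\begin{prop}\label{prop:upper}
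For all $\beta\in[1,\infty]$, $T>0$ and $a\ge1$,
\[
T\,p_\beta(T,a)\le U_\beta(T,a)\le Ca^2T^{1/3}.
\]
\end{prop}

\begin{proof}
The first inequality holds by monotonicity in $T$. Fix $K\ge 1$ such that the factor $Ce^{-cK^2}$ in \eqref{eq:shape2} is at most $1/4$. Take $c_0$ and $\beta_0$ from Lemma~\ref{lem:push}, for this $K$ and $A=1$. By monotonicity in $a$, it suffices to show that
\[
s:=\sup_{a\ge\beta_0}a^{-2}U_\beta(T,a)\le CT^{1/3}.
\]
Clearly $s\le T<\infty$. Choose $a\ge\beta_0$ with $a^{-2}U_\beta(T,a)\ge s/2$, and put $T':=T/a^3$ and $U:=U_{a\beta}(T',1)$. By \eqref{eq:Uscale}, we have $s\le2aU$ and
\[
U_{a\beta}(T',b)=a^{-3}U_\beta(T,ab)\le s\,b^2/a\le2U\,b^2,\qquad b\ge1 .
\]
We now work in model $a\beta$, noting that $a\beta\ge\beta_0$. Estimate \eqref{eq:shape2} with $\rho=2U$ shows that
\[
\int_0^{T'}\pr{R_t\le1,\ \|\eta_t\|\le K}\dd t\ge U-U/2=U/2 .
\]
On the event $\{R_t\le1,\ \|\eta_t\|\le K\}$, Lemma~\ref{lem:push} applied to the noise after time $t$ shows that $M_{t+1}-M_t\ge1$ with conditional probability at least $c_0$. Hence
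\[
c_0U/2\le\int_0^{T'}\E{M_{t+1}-M_t}\dd t\le\E{M_{T'+1}} .
\]
If $T'\ge1$, then \eqref{eq:EM} gives $U\le C(T')^{1/3}$. If $T'<1$, then $U\le T'\le(T')^{1/3}$. In both cases, $s\le2aU\le CT^{1/3}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We now pass to the limit in the occupation measure of the reflected process. Existence of limit points follows from Section~\ref{sec:upper}, and the main work is to prove uniqueness.

Let $\Omega$ be the space of pairs $(r,z)$, where $r\ge0$ and $z\in C[0,\infty)$ with $z_0=0$. We think of $r$ as the current distance to the running maximum and of $z$ as the future increments. Define
\[
z^*_t:=\max_{u\le t}|z_u|,\qquad L_t:=\Bigl(\max_{u\le t}z_u-r\Bigr)^+,\qquad r_t:=r+L_t-z_t,\qquad \tau_t(r,z):=(r_t,\ z_{t+\cdot}-z_t).
\]
The maps $\tau_t$ are continuous and form a semigroup, and $L_{t+u}=L_t+L_u\circ\tau_t$. At the point $(0,Z)$, we have $L_t=M_t$ and $r_t=R_t$.

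A Borel function $F$ on $\Omega$ is called \emph{tame} if $|F|\le n(1+z^*_n)^n(1+r)^{-3}$ for some $n$. Examples are $L_1$, $\ind_{\{z_1>r\}}$, and all bounded functions that vanish for large $r$. If $F$ is tame, then so is $F\circ\tau_t$, because $1+r\le(1+r_t)(1+z^*_t)$.

Let $\cE:=\{\eta\in\cC:\eta(0)=0,\ \eta(x)=o(|x|)\text{ as }|x|\to\infty\}$. This is a separable Banach space under $\|\cdot\|$. For a measure $\pi$ on $\cE\times[0,\infty)$, put
\[
\bar\pi:=(1+r)^{-3}\pi,\qquad \nu^\pi(F):=\int\E{F(r,Z^\eta)}\,\pi(\mathrm d\eta,\mathrm dr).
\]
We call $\pi$ \emph{admissible} for model $\beta$ if the following two conditions hold.
\begin{enumerate}
\item[(A1)] For some $C$, we have $\bar\pi(\eta\in E)\le C\ell\,\pr{B\in E}^{1/2}$ for all $\ell\ge1$ and all $\ell$-local $E$. In particular, $\bar\pi$ is finite.
\item[(A2)] The measure $\nu^\pi$ is invariant under every $\tau_t$, and $\nu^\pi(L_1)=1$.
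\end{enumerate}

\begin{lem}\label{lem:limit}
Let $\beta_k\to\beta$ and $T_k\to\infty$, and set
\[
\nu_k(F):=\frac1{\fm\,T_k^{1/3}}\int_0^{T_k}\E{F(\tau_t(0,Z))}\dd t\qquad\text{in model }\beta_k .
\]
There are a subsequence and a measure $\pi$, admissible for model $\beta$, such that $\nu_k(F)\to\nu^\pi(F)$ along the subsequence for every tame $F$ that is continuous $\nu^\pi$-a.e.
\end{lem}

\begin{proof}
By (K1), $\nu_k=\nu^{\pi_k}$ in model $\beta_k$, where
\[
\pi_k:=\frac1{\fm\,T_k^{1/3}}\int_0^{T_k}\pr{(\eta_t,R_t)\in\cdot\,}\dd t .
\]
Proposition~\ref{prop:upper} allows us to apply Lemma~\ref{lem:shape} with $\rho=CT_k^{1/3}$. Summing over dyadic ranges of $r$, we find that $\pi_k$ satisfies (A1) uniformly in $k$, and that
\begin{equation}\label{eq:tight}
\bar\pi_k(r>K)\le C/K,\qquad\bar\pi_k(\|\eta\|_*>K)\le Ce^{-cK^2},\qquad K\ge1 .
\end{equation}
By (A1), the restrictions $\eta|_{[-\ell,\ell]}$ are tight for each $\ell$. A subset of $\cE$ that is bounded in $\|\cdot\|_*$ and locally equicontinuous is relatively compact. So $(\bar\pi_k)$ is tight, and along a subsequence it converges weakly to a finite measure $\bar\pi$. Put $\pi:=(1+r)^3\bar\pi$. The bound (A1) passes to the limit for open subsets of $C[-\ell,\ell]$, and then to all Borel subsets by outer regularity of the Wiener measure.

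By Lemma~\ref{lem:cont}, the finite measures $(1+r)^{-3}\nu_k$ converge weakly to $(1+r)^{-3}\nu^\pi$. Young's inequality gives $|\eta|\le\|\eta\|_*^4+w$, and hence
\[
\max_{t\le n}|Z^\eta_t|\le\|\eta\|_*^4+\sup_{\|f\|\le1}\max_{t\le n}|h^f_t(0)| .
\]
By \eqref{eq:tight} and Lemma~\ref{lem:moments}, each moment of $z^*_n$ under $(1+r)^{-3}\nu_k$ is bounded in $k$. Thus $(1+r)^3F$ is uniformly integrable for tame $F$, which proves the asserted convergence.

It remains to check (A2). If $F$ is bounded and continuous and vanishes for large $r$, then
\[
|\nu_k(F\circ\tau_t)-\nu_k(F)|\le\frac{2t\sup|F|}{\fm\,T_k^{1/3}}\longrightarrow0,
\]
so $\nu^\pi$ is invariant. Finally, $\nu_k(L_1)=(\fm\,T_k^{1/3})^{-1}\int_0^{T_k}\E{M_{t+1}-M_t}\dd t\to1$ by \eqref{eq:EM}.
\end{proof}

Under an admissible measure, $\eta$ need not look Brownian on large scales. It is, however, of diffusive size on most scales.

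\begin{lem}\label{lem:scales}
If $\pi$ satisfies {\rm(A1)}, then for $\pi$-almost every $(\eta,r)$,
\begin{equation}\label{eq:good}
\sum_{j=0}^n\|\eta^{(2^j)}\|=O(n),\qquad n\to\infty .
\end{equation}
\end{lem}

\begin{proof}
Put $\chi_0:=\max_{[-1,1]}|\eta|$ and, for $i\ge1$,
\[
\chi_i:=2^{-i}\max_{4^{i-1}\le|x|\le4^i}\bigl|\eta(x)-\eta(4^{i-1}\operatorname{sgn}x)\bigr| .
\]
For $\eta=B$, these variables are independent and $\E{e^{\chi_i}}\le C$. Applying (A1) with $\ell=4^n$, we get
\[
\bar\pi(\chi_0+\dots+\chi_n>bn)\le C\,4^n\,(C^{n+1}e^{-bn})^{1/2},
\]
which is summable in $n$ if $b$ is large. Hence $\chi_0+\dots+\chi_n=O(n)$ almost everywhere.

Given $x$, let $k\ge0$ be minimal with $|x|\le4^k$. Then $w(x)\ge4^{k-1}$ and $|\eta^{(2^j)}(x)|\le\sum_{i\le j+k}2^{i-j}\chi_i$. It follows that $\|\eta^{(2^j)}\|\le4\sum_{i\ge0}2^{-|i-j|}\chi_i$. Summing over $j\le n$ gives at most $C\sum_i\chi_i\min\{1,2^{n-i}\}=O(n)$.
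\end{proof}

Next we couple two reflected processes. Their distances to the maximum need not stay close forever. We only show that they are close during infinitely many time windows, each of which accounts for a fixed fraction of the growth of the maximum so far.

\begin{lem}\label{lem:windows}
Fix $\beta$, $\epsilon\in(0,1)$, $r,r'\ge0$, and $\eta,\eta'\in\cE$ satisfying \eqref{eq:good}. Let $h,h'$ start from $\eta,\eta'$ and be driven by independent noises in $[0,1]$ and by the same noise after time $1$. Put $z_t:=-\sigma h_t(0)$ and $z'_t:=-\sigma h'_t(0)$, and let $L_t,r_t$ and $L'_t,r'_t$ be associated with $(r,z)$ and $(r',z')$.

Almost surely, there is $N<\infty$ such that for infinitely many $j$ there are times $8^j\le u<v$ with
\begin{gather}
\osc_{[u,v]}(z-z')\le\epsilon,\qquad \max_{u\le t\le v}|r_t-r'_t|\le\epsilon,\label{eq:win1}\\
L_v-L_u=2^j,\qquad|L'_v-L'_u-2^j|\le\epsilon,\qquad L_v,\,L'_v\le N2^j .\label{eq:win2}
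\end{gather}
In particular, $L_t\to\infty$ almost surely.
\end{lem}

\begin{proof}
Write $a:=2^j$ and
\[
G_j:=a^{-1}\bigl(r+r'+z^*_{a^3}+(z')^*_{a^3}\bigr)+\|(h_{a^3})^{(a)}\|+\|(h'_{a^3})^{(a)}\| .
\]
By \eqref{eq:good}, the sum $\|\eta^{(a)}\|+\|(\eta')^{(a)}\|$ is bounded along a subsequence of $j$. By \eqref{eq:scaling} and Lemma~\ref{lem:moments}, so is $\E{G_j}$. Fatou's lemma gives $\liminf_jG_j<\infty$ almost surely. It is therefore enough to fix an integer $K\ge1$ and to work on the event that $G_j\le K$ infinitely often.

Take $A$ from Lemma~\ref{lem:coal}, applied with $K$ and $\epsilon/2$. Take $K_1\ge K$ such that, for every $\beta$, with probability at least $3/4$ both variables in Lemma~\ref{lem:moments} (with $n=u=1$) are at most $K_1$. Take $\delta$ and $c_0$ from Lemma~\ref{lem:push}, applied with $K_1$ and $A$.

Rescale by $a$ as in \eqref{eq:scaling}, which gives model $a\beta$. Let $E_j$ be the event that the rescaled noise in $[1,2]$ realizes the two events from Lemmas~\ref{lem:coal} and \ref{lem:moments}, and that the rescaled noise in $[2,3]$ realizes the event from Lemma~\ref{lem:push}. For large $j$, we have $\pr{E_j}\ge c_0/2$. In the original time units, $E_j$ is independent of the past up to time $8^j$ and is determined by time $8^{j+1}$. By the conditional Borel--Cantelli lemma, $\{G_j\le K\}\cap E_j$ occurs infinitely often, almost surely on the event under consideration.

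Take such a $j$, large, and let $J:=[2a^3,(2+\delta)a^3]$. Then $r$, $r'$, $z^*_{2a^3}$ and $(z')^*_{2a^3}$ are at most $K_1a$. The rescaled profiles $g,g'$ at rescaled time $2$ have norms at most $K_1$ and satisfy $\osc_I(g-g')\le\epsilon/(2a\beta)$, where $I:=[-A,A]$. By monotonicity, $h^{g_I}-h^{g'_I}$ lies between $\min_I(g-g')$ and $\max_I(g-g')$. So Lemma~\ref{lem:push} gives, in the original units,
\begin{equation}\label{eq:oscJ}
\osc_J(z-z')\le a\Bigl(\frac\epsilon{2a\beta}+2\kappa_{a\beta}\Bigr)\le\epsilon,\qquad z_{(2+\delta)a^3}\ge(3K_1+2)a .
\end{equation}

Let $u$ and $v$ be the first times at which $z$ reaches $(3K_1+1)a$ and $(3K_1+2)a$. Both belong to $J$, and $z'_u\ge z_u-2K_1a-\epsilon\ge K_1a$. Thus, for $t\in[u,v]$, both running maxima are attained within $J$:
\[
r+L_t=\max_{[2a^3,t]}z,\qquad r'+L'_t=\max_{[2a^3,t]}z' .
\]
Together with \eqref{eq:oscJ}, this gives \eqref{eq:win1} and \eqref{eq:win2}, with $N=5K_1+3$.
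\end{proof}

We use Hopf's ratio ergodic theorem in the following form (see \cite[Sections~1.1 and 2.2]{Aar}). Let $\tau$ preserve a $\sigma$-finite measure $\nu$. Let $F,G\ge0$ be integrable with $\sum_kG\circ\tau^k=\infty$ a.e., so that $\tau$ is conservative. Then $\sum_{k<n}F\circ\tau^k/\sum_{k<n}G\circ\tau^k$ converges a.e.\ to a finite limit $\Lambda$, and $\nu(F)=\nu(\Lambda G)$. Ergodicity is not required.

\begin{prop}\label{prop:unique}
For each $\beta\in[1,\infty]$, all admissible $\pi$ yield the same measure $\nu^\pi=:\nu_\beta$. Moreover, $L_t\to\infty$ holds $\nu_\beta$-almost everywhere.
\end{prop}

\begin{proof}
Let $\pi,\pi'$ be admissible, and write $\nu,\nu'$ for the corresponding measures. By Lemmas~\ref{lem:scales} and \ref{lem:windows}, we have $L_t\to\infty$ a.e.\ under both.

Let $F\ge0$ be a bounded Lipschitz function of $(r,z|_{[0,n]})$ that vanishes for $r\ge b$. Such functions determine $\nu$, so it suffices to prove that $\nu(F)=\nu'(F)$. Put $F_0:=\ind_{\{r\le b+1\}}$ and $\Sigma_tF:=\sum_{0\le k<t}F\circ\tau_k$, where $k$ runs over the integers. Hopf's theorem with $\tau=\tau_1$ and $G=L_1$ gives
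\begin{equation}\label{eq:hopf}
\frac{\Sigma_tF}{L_t}\longrightarrow\Lambda_F<\infty\quad\nu\text{-a.e.},\qquad\nu(F)=\nu(\Lambda_FL_1).
\end{equation}
The convergence holds along real $t$, since $F$ is bounded and $L_t\uparrow\infty$. The same statements hold for $F_0$, and under $\nu'$.

For $\pi\otimes\pi'$-almost every pair of initial states, we may use the coupling of Lemma~\ref{lem:windows}, and \eqref{eq:hopf} applies almost surely to each of the two paths. Primes will indicate evaluation at $(r',z')$. Along the windows $[u,v]$, relations \eqref{eq:win2} and \eqref{eq:hopf} imply that
\[
\frac{\Sigma_vF-\Sigma_uF}{2^j}\to\Lambda_F,\qquad\frac{\Sigma'_vF-\Sigma'_uF}{2^j}\to\Lambda'_F,\qquad\frac{\Sigma_vF_0-\Sigma_uF_0}{2^j}\to\Lambda_{F_0}.
\]
For $u\le k\le v-n$, relation \eqref{eq:win1} gives
\[
|F(\tau_k(r,z))-F(\tau_k(r',z'))|\le C\epsilon\,F_0(\tau_k(r,z)),
\]
where $C$ depends only on $F$. At most $n+1$ other terms occur in the window. Hence $|\Lambda_F-\Lambda'_F|\le C\epsilon\Lambda_{F_0}$. The coupling does not depend on $\epsilon$, so $\Lambda_F=\Lambda'_F$ almost surely.

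Denote by $\omega_0,\omega'_0$ the two independent noises in $[0,1]$, and by $\omega_1$ the common noise after time $1$. We have shown that
\[
\Lambda_F(\eta,r,\omega_0,\omega_1)=\Lambda'_F(\eta',r',\omega'_0,\omega_1)
\]
almost everywhere with respect to a product measure. By Fubini's theorem, both sides agree a.e.\ with a function $\Lambda(\omega_1)$ of $\omega_1$ alone. But $L_1$ depends only on $(\eta,r,\omega_0)$. Therefore $\nu(F)=\E{\Lambda}\nu(L_1)=\E{\Lambda}$, and in the same way $\nu'(F)=\E{\Lambda}$.
\end{proof}

Combining Lemma~\ref{lem:limit} and Proposition~\ref{prop:unique}, we obtain a general limit theorem.

\begin{lem}\label{lem:tauber}
Let $\beta_k\to\beta$ and $T_k\to\infty$. Let $F\ge0$ be tame and continuous $\nu_\beta$-a.e. Suppose that $q_k(t):=\E{F(\tau_t(0,Z))}$, computed in model $\beta_k$, is nonincreasing in $t$. Then
\[
T_k^{2/3}q_k(T_k)\longrightarrow\tfrac13\,\fm\,\nu_\beta(F)<\infty .
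\]
\end{lem}

\begin{proof}
Since the limit in Lemma~\ref{lem:limit} is unique, convergence holds along the whole sequence. Applying this to $(\lambda T_k)$, we get $T_k^{-1/3}\int_0^{\lambda T_k}q_k\to\fm\lambda^{1/3}\nu_\beta(F)$ for every $\lambda>0$. So the average of $T_k^{2/3}q_k$ over the interval between $T_k$ and $\lambda T_k$ tends to $\fm\,\nu_\beta(F)(\lambda^{1/3}-1)/(\lambda-1)$. This average is a lower bound for $T_k^{2/3}q_k(T_k)$ if $\lambda>1$ and an upper bound if $\lambda<1$. Now let $\lambda\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x>0$ and $F:=\ind_{\{r\le x\}}$. By \eqref{eq:reversal}, $\E{F(\tau_t(0,Z))}=p_\beta(t,x)$, which is nonincreasing in $t$.

\textit{Continuity:} By invariance, $\nu_\beta(r=x)=\nu_\beta(r_1=x)$. If $r_1=x>0$, then $L$ is constant near time $1$, so $z_1=r+L_u-x$ for some rational $u<1$. Fix an initial state and $u$, and condition on the noise up to time $u$. This determines $L_u$ and the profile at time $u$, which belongs to $\cC$ by Lemma~\ref{lem:moments}. By (K1) and (K6), the equality has probability zero. Hence $F$ is continuous $\nu_\beta$-a.e.

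\textit{Positivity:} Suppose that $\nu_\beta(r\le x)=0$. By invariance and continuity of paths, $r_t\ge x$ for all $t$, almost everywhere. Then $L_1=0$ a.e., which contradicts $\nu_\beta(L_1)=1$.

\textit{Conclusion:} Put
\begin{equation}\label{eq:constants}
C_\sigma:=\tfrac13\,\fm\,\nu_\infty(r\le1),\qquad V_\sigma(x):=\tfrac13\,\fm\,\nu_1(r\le x),
\end{equation}
where $\nu_\infty$ and $\nu_1$ are the measures of Proposition~\ref{prop:unique}. Part 2 is Lemma~\ref{lem:tauber} with $\beta_k=1$. Part 1 follows from the case $\beta_k=\infty$ and the identity $p_\infty(T,x)=p_\infty(T/x^3,1)$. For part 3, \eqref{eq:Uscale} gives $p_1(T,x)=p_x(T/x^3,1)$, and we apply Lemma~\ref{lem:tauber} with $F=\ind_{\{r\le1\}}$ to the models $x\to\infty$ and the times $T/x^3\to\infty$. Letting $T$ grow sufficiently fast with $x$, we obtain $V_\sigma(x)\sim C_\sigma x^2$.
\end{proof}

\begin{remark}
\begin{enumerate}
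\item In \eqref{eq:constants}, $\nu_\beta(r\le x)$ is the mean time spent within distance $x$ of the running maximum, per unit increase of that maximum. We have no closed formula for it, and we do not know whether $C_{+1}=C_{-1}$.
\item Stationarity of the initial condition is essential. For a flat initial condition, the simulations in \cite{KK} indicate different exponents for the two signs, about $1.2$ and $1.6$. Our method does not address them.
\end{enumerate}
\end{remark}

\section{Some related quantities}\label{sec:related}
Other choices of $F$ in Lemma~\ref{lem:tauber} lead to Proposition~\ref{prop:related}. Throughout this section, $\beta_k=\beta\in\{1,\infty\}$.

\begin{proof}[Proof of Proposition~\ref{prop:related}]
\textit{Part 1:} Let $F:=\ind_{\{z_1>r\}}$. Property (K4) with horizon $t+1$ gives
\[
\pr{\sigma X_u<0,\ 1\le u\le t+1}=\pr{Z_{t+1}>M_t}=\E{F(\tau_t(0,Z))},
\]
and this is nonincreasing in $t$. The function $F$ is tame, and $\nu_\beta(z_1=r)=0$ by (K6). Lemma~\ref{lem:tauber} yields the asymptotics, with $D_\sigma:=\fm\,\nu_\beta(z_1>r)/3$.

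Suppose that $D_\sigma=0$. By invariance and continuity, $z_{t+1}\le r+L_t$ for all $t$, almost everywhere. Then $L_n=L_1$ for all integers $n\ge1$, by induction. This contradicts $L_t\to\infty$, so $D_\sigma>0$.

Finally, $\zeta<\epsilon$ means that $X$ is strictly positive or strictly negative throughout $[\epsilon,1]$. The statement about $\zeta$ thus follows from self-similarity.

\textit{Part 2:} Let $\Phi\ge0$ be bounded and continuous on $C[0,n]$, and set $\hat z_u:=\sigma(z_{n-u}-z_n)$ for $u\le n$. By (K4) with horizon $t+n$,
\[
\mathbb E\Bigl[\Phi(X|_{[0,n]})\,;\ \max_{u\le t+n}\sigma X_u\le x\Bigr]=\E{F(\tau_t(0,Z))},\qquad F:=\Phi(\hat z)\,\ind_{\{r_n\le x\}} .
\]
The left-hand side is nonincreasing in $t$. The function $F$ is tame, and it is continuous a.e.\ because $\nu_\beta(r_n=x)=\nu_\beta(r=x)=0$. Apply Lemma~\ref{lem:tauber} to $\Phi$ and to the constant function $1$, and take the quotient. The conditional law of $X|_{[0,n]}$ then converges to the law of $\hat z$ under the probability measure $\nu_\beta(\,\cdot\mid r_n\le x)$. Since $n$ is arbitrary, the proof is complete.
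\end{proof}

\section{Proof of Proposition~\ref{prop:counter}}\label{sec:counter}
We randomize the position and the scale of a self-affine function, a classical way of producing SSSI processes (cf.\ \cite{Ver}). We choose a function that returns to its previous maximum very often without exceeding it.

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Consider the walk with $27$ steps
\[
(s_0,\dots,s_{27}):=(0,1,0,1,\dots,0,1,\ 2,3,2,3,\dots,2,3),\qquad s_{13}=1,\ s_{14}=2 .
\]
By the contraction principle, there is a continuous $\phi\colon[0,1]\to[0,1]$ with $\phi(0)=0$, $\phi(1)=1$ and
\[
3\,\phi\bigl((i+x)/27\bigr)=s_i+(s_{i+1}-s_i)\phi(x),\qquad 0\le i\le26,\ x\in[0,1].
\]
Extend it to $\R$ by $\phi(x+1)=1-\phi(x)$. On each $27$-adic interval of generation $j\ge0$, the function $\phi$ is a translated and time-rescaled copy of $\pm3^{-j}\phi|_{[0,1]}$. Hence its oscillation on any interval of length $\ell\le1$ lies between $c\ell^{1/3}$ and $C\ell^{1/3}$. Moreover, its maximum over a $27$-adic interval is attained in exactly $13$ of the $27$ closed subintervals of the next generation.

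Let $V$ and $\Theta$ be independent and uniformly distributed on $[0,2]$ and $[1,k]$, and put
\[
Y^k_t:=3^\Theta\bigl(\phi(V+27^{-\Theta}t)-\phi(V)\bigr).
\]
These processes are symmetric, have stationary increments, and satisfy the two pathwise bounds of the proposition uniformly in $k$. Let $Y$ be a subsequential weak limit as $k\to\infty$; it inherits these properties. Replacing $Y^k_t$ by $\lambda^{-1/3}Y^k_{\lambda t}$ amounts to shifting $\Theta$ by a constant, which changes its law by $O(1/k)$ in total variation. So $Y$ is self-similar of index $1/3$.

Fix $l\ge1$, condition on $\Theta$, and let $I$ be the interval of generation $j:=\lfloor\Theta\rfloor-1$ that contains $V$. With probability at least $\frac{12}{13}(13/27)^l$, the point $V$ is not in the last of the $27$ subintervals of $I$, and the interval of generation $j+l$ containing $V$ also contains a maximizer of $\phi|_I$. In that case $[V,V+27^{-\Theta}]\subset I$, and $\max_{t\le1}Y^k_t\le3^{\Theta-j-l}\le3^{2-l}$. This is a closed condition on the path. By the portmanteau theorem and self-similarity,
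\[
\pr{Y_t\le1,\ 0\le t\le27^{\,l-2}}=\mathbb P\Bigl[\max_{t\le1}Y_t\le3^{2-l}\Bigr]\ge\tfrac{12}{13}\,(13/27)^l .
\]
Since $13/27>27^{-1/4}$, the proposition follows.
\end{proof}

\begin{thebibliography}{CGPS13}
\small
\bibitem[Aar97]{Aar} J.~Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.

\bibitem[AB13]{AB} F.~Aurzada and C.~Baumgarten, \emph{Persistence of fractional Brownian motion with moving boundaries and applications}, arXiv:1301.0424 (2013).

\bibitem[AGP18]{AGP} F.~Aurzada, N.~Guillotin-Plantard and F.~P\`ene, \emph{Persistence probabilities for stationary increment processes}, Stochastic Process. Appl. \textbf{128} (2018), 1750--1771.

\bibitem[AJRS22]{AJRS} T.~Alberts, C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen, \emph{The Green's function of the parabolic Anderson model and the continuum directed polymer}, arXiv:2208.11255.

\bibitem[AS15]{AS} F.~Aurzada and T.~Simon, \emph{Persistence probabilities and exponents}, L\'evy Matters V, Lecture Notes in Math. \textbf{2149}, Springer, 2015.

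\bibitem[Aur11]{Aur} F.~Aurzada, \emph{On the one-sided exit problem for fractional Brownian motion}, Electron. Commun. Probab. \textbf{16} (2011), 392--404.

\bibitem[BBE97]{BBE} M.~Babillot, P.~Bougerol and L.~Elie, \emph{The random difference equation $X_n=A_nX_{n-1}+B_n$ in the critical case}, Ann. Probab. \textbf{25} (1997), 478--493.

\bibitem[BBS21]{BBS} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen, \emph{Local stationarity in exponential last-passage percolation}, Probab. Theory Related Fields \textbf{180} (2021), 113--162.

\bibitem[BG97]{BG} L.~Bertini and G.~Giacomin, \emph{Stochastic Burgers and KPZ equations from particle systems}, Comm. Math. Phys. \textbf{183} (1997), 571--607.

\bibitem[BMS13]{BMS} A.~J. Bray, S.~N. Majumdar and G.~Schehr, \emph{Persistence and first-passage properties in non-equilibrium systems}, Adv. Phys. \textbf{62} (2013), 225--361.

\bibitem[BSS24]{BSS} O.~Busani, T.~Sepp\"al\"ainen and E.~Sorensen, \emph{The stationary horizon and semi-infinite geodesics in the directed landscape}, Ann. Probab. \textbf{52} (2024), 1--66.

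\bibitem[CG20]{CG} I.~Corwin and P.~Ghosal, \emph{KPZ equation tails for general initial data}, Electron. J. Probab. \textbf{25} (2020); arXiv:1810.07129.

\bibitem[CGPS13]{CGPS} F.~Castell, N.~Guillotin-Plantard, F.~P\`ene and B.~Schapira, \emph{On the one-sided exit problem for stable processes in random scenery}, Electron. Commun. Probab. \textbf{18} (2013).

\bibitem[CH14]{CH} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014), 441--508.

\bibitem[CHN21]{CHN} L.~Chen, Y.~Hu and D.~Nualart, \emph{Regularity and strict positivity of densities for the nonlinear stochastic heat equation}, Mem. Amer. Math. Soc. \textbf{273} (2021).

\bibitem[CP15]{CP} E.~Cator and L.~P.~R. Pimentel, \emph{On the local fluctuations of last-passage percolation models}, Stochastic Process. Appl. \textbf{125} (2015), 538--551.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022), 201--285.

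\bibitem[GRSS23]{GRSS} S.~Groathouse, F.~Rassoul-Agha, T.~Sepp\"al\"ainen and E.~Sorensen, \emph{Jointly invariant measures for the Kardar--Parisi--Zhang equation}, arXiv:2309.17276.

\bibitem[Joh03]{Joh} K.~Johansson, \emph{Discrete polynuclear growth and determinantal processes}, Comm. Math. Phys. \textbf{242} (2003), 277--329.

\bibitem[K+97]{Krug} J.~Krug, H.~Kallabis, S.~N. Majumdar, S.~J. Cornell, A.~J. Bray and C.~Sire, \emph{Persistence exponents for fluctuating interfaces}, Phys. Rev. E \textbf{56} (1997), 2702--2712.

\bibitem[KK99]{KK} H.~Kallabis and J.~Krug, \emph{Persistence of Kardar--Parisi--Zhang interfaces}, Europhys. Lett. \textbf{45} (1999), 20--25.

\bibitem[KPZ86]{KPZ} M.~Kardar, G.~Parisi and Y.-C. Zhang, \emph{Dynamic scaling of growing interfaces}, Phys. Rev. Lett. \textbf{56} (1986), 889--892.

\bibitem[M+03]{Mer} J.~Merikoski, J.~Maunuksela, M.~Myllys, J.~Timonen and M.~J. Alava, \emph{Temporal and spatial persistence of combustion fronts in paper}, Phys. Rev. Lett. \textbf{90} (2003), 024501.

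\bibitem[Mol99]{Mol} G.~M. Molchan, \emph{Maximum of a fractional Brownian motion: probabilities of small values}, Comm. Math. Phys. \textbf{205} (1999), 97--111.

\bibitem[M\"on26]{Mon} C.~M\"onch, \emph{Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion}, arXiv:2607.21374.

\bibitem[MQR21]{MQR} K.~Matetski, J.~Quastel and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021), 115--203.

\bibitem[NQR20]{NQR} M.~Nica, J.~Quastel and D.~Remenik, \emph{One-sided reflected Brownian motions and the KPZ fixed point}, Forum Math. Sigma \textbf{8} (2020), e63.

\bibitem[RRV11]{RRV} J.~Ram\'irez, B.~Rider and B.~Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. \textbf{24} (2011), 919--944.

\bibitem[Ver85]{Ver} W.~Vervaat, \emph{Sample path properties of self-similar processes with stationary increments}, Ann. Probab. \textbf{13} (1985), 1--27.

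\bibitem[Wu23]{Wu} X.~Wu, \emph{The KPZ equation and the directed landscape}, arXiv:2301.00547.
\end{thebibliography}
\end{document}
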